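\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\V{\mathbb V}
\def\G{\mathbf G}
\def\D{\mathcal D}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\fl{\mathfrak l}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\vol}{vol}

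\title[Integrable difference equations and Shimura varieties]{Integrable linear difference equations and Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider linear difference systems over an algebraically closed field $K$ of finite transcendence degree over $\C$, with respect to any automorphism $\sigma$ whose fixed field is $\C$. Thus $\sigma$ may come from a rational map or an algebraic correspondence in any dimension. A system is integrable if it is compatible with a flat connection, which may have arbitrary singularities. We show that every simple quotient of the Galois group of such a connection comes from a Shimura variety on which a power of $\sigma$ acts as a Hecke correspondence. If there is no such variety, and in particular if $\sigma$ comes from a rational map, the Galois groups of integrable and projectively integrable systems are virtually solvable. Finally, we determine the pairs $(K,\sigma)$ for which all transcendental solutions of linear difference equations are hypertranscendental, and prove that Mahler functions of several variables are rational or hypertranscendental.
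\end{abstract}

\maketitle

\section{Introduction}

The Galois theory of Hardouin and Singer \cite{HS} turns the search for differential relations among the solutions of a system
\begin{equation}\label{sys}
\sigma(Y)=AY
\end{equation}
into a question about groups. The main obstacles to hypertranscendence are the \emph{integrable} systems, which are compatible with a linear differential system. For shifts, $q$-dilations and Mahler operators on $\C(x)$, Sch\"afke and Singer \cite{SS} reduced these to systems with constant coefficients. Arreche and Singer \cite{AS} deduced that integrable and projectively integrable systems have solvable Galois groups. Building on this, Adamczewski, Dreyfus and Hardouin \cite{ADH} proved that the Laurent series solutions of \eqref{sys} are rational or hypertranscendental. There are related results for isogenies of elliptic curves \cite{dSHR} and for first-order equations attached to a rational function of one variable \cite{DFM}. In all this work the base is a curve. Much less is known in several variables. Even for Mahler functions, the weaker alternative ``rational or transcendental'' was obtained only recently, by Brechler \cite{Bre}.

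Solvability is not a formal consequence of integrability. The Picard--Fuchs equation of the family of elliptic curves has Galois group $\mathrm{SL}_2$, and it is compatible with the substitution $j(\tau)\mapsto j(2\tau)$. One is thus led to ask which difference fields carry integrable systems with large Galois groups, and where these systems come from.

In this paper we answer this question for difference fields of any finite transcendence degree. Let $K$ be algebraically closed and of finite transcendence degree over $\C$, and let $\sigma$ be a $\C$-automorphism of $K$ with fixed field $\C$. Geometrically, $\sigma$ is a dominant rational self-map or a correspondence on an algebraic variety, without first integrals. Call \eqref{sys} integrable if it is compatible with a flat connection $dY=BY$ in all the variables. We prove that \emph{every simple quotient of the Galois group of this connection is pulled back from a Shimura variety on which a power of $\sigma$ acts as a Hecke correspondence} (Theorems~\ref{simple} and~\ref{main}). Nothing is assumed about the singularities or the monodromy of the connection. In particular, no such quotient is of type $G_2$, $F_4$ or $E_8$. If $(K,\sigma)$ has no Shimura variety as a factor, then the difference Galois group of every integrable or projectively integrable system has solvable identity component. This applies to \emph{every rational map without first integrals, in every dimension}. An example built from Siegel modular functions shows that solvability does fail for correspondences.

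We then study differentially algebraic solutions of arbitrary systems \eqref{sys}. We show that the analogue of the theorem of \cite{ADH} holds for $(K,\sigma)$, for all powers of $\sigma$ and in all extension fields without new differential constants, if and only if two things are absent: a Shimura factor, and a closed $1$-form that a power of $\sigma$ multiplies by a constant (Theorem~\ref{dich}). Monomial maps do have such forms, but our method applies to them as well. It shows that a Mahler function of several variables, for a matrix with no root of unity as eigenvalue, is rational or hypertranscendental (Corollary~\ref{mahler}).

The closest earlier results concern rank two. Lo Bianco, Pereira, Rousseau and Touzet \cite{LPRT} study rational maps that preserve a transversely projective foliation, using the classification of rank two connections in \cite{CS,LPT}. For a correspondence that preserves the uniformizing connection of a hyperbolic curve, the appearance of Shimura curves follows from Margulis's commensurator criterion \cite{Mar}; see \cite{SMo}. Our proof also draws on several known ideas. The use of harmonic maps to buildings to prove integrality, and of the scaling of Higgs fields to produce Hodge structures, goes back to Gromov, Schoen and Simpson; see \cite{Sim,CS}. The stabilizer argument in Theorem~\ref{simple} is modeled on one of Edixhoven \cite{Edi}. Irregular singularities are handled with the results of Katz \cite{Katz} and Bitoun \cite{Bit} on $p$-curvature. What links these tools here is that each obstruction to being of Shimura type produces a closed $1$-form fixed by a power of $\sigma$, and that such forms come only from translations on commutative algebraic groups.

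Section~\ref{s2} treats these translations and removes the irregular singularities. Section~\ref{s3} classifies the invariant connections with simple Galois group. Section~\ref{s4} draws the consequences for integrable systems, and Section~\ref{s5} those for hypertranscendence.

\section{Connections and translations}\label{s2}

Throughout, $K$ is an algebraically closed field of finite transcendence degree $n$ over $\C$, and $\sigma$ is a $\C$-automorphism of $K$ with $K^\sigma=\C$. An element with a finite orbit is constant, since the symmetric functions of its orbit are. We may therefore replace $\sigma$ by a positive power. If $K$ is the algebraic closure of a field $K_0$ with $\sigma(K_0)\subset K_0$, then the hypothesis follows from $K_0^\sigma=\C$, because the minimal polynomial of a fixed element is fixed. The \emph{$\sigma$-Galois group} of \eqref{sys} is that of \cite{PS97}. Its identity component is not affected by passing to a power of $\sigma$.

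A \emph{model} is a smooth quasi-projective variety $U$ with an embedding $\C(U)\subset K$ such that $K$ is algebraic over $\C(U)$. Any finite set of data over $K$ is defined on some model. Given $U$, the map $\sigma^j$ is represented by a \emph{correspondence}: a model $Z$ with \'etale morphisms $p_1,p_2:Z\to U$ such that $p_1^*$ is the inclusion and $p_2^*$ is $\sigma^j$.

A \emph{connection} is a finite-dimensional $K$-vector space $M$ with a flat connection $\nabla:M\to\Omega^1_K\otimes M$, where $\Omega^1_K=\Omega^1_{K/\C}$. Its Galois group $\Gal(M)$, in the sense of \cite[App.~D]{PS03}, is connected because $K$ is algebraically closed. We call $M$ \emph{invariant} if $\sigma^*M\simeq M$. An isomorphism amounts to a $\sigma$-semilinear bijection of $M$ that commutes with $\nabla$; we denote it by $\sigma$ again.

\begin{defn}
The system \eqref{sys} with $A\in\GL_r(K)$ is \emph{integrable} if there is an $r\times r$ matrix $B$ over $\Omega^1_K$ such that
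\[
dB=B\wedge B,\qquad \sigma(B)=ABA^{-1}+dA\,A^{-1}.
\]
It is \emph{projectively integrable} if there is such a $B$ for which the second equation holds modulo scalar matrices.
\end{defn}

In the integrable case, $dY=BY$ defines an invariant connection. Every invariant connection arises in this way.

A connection is \emph{simple} if its space of solutions is a simple Lie algebra $\g$ on which $\Gal(M)$ acts as the adjoint group $G$. Such an $M$ is irreducible and carries a horizontal bracket. The bracket is unique up to a scalar, since $\dim\Hom_G(\Lambda^2\g,\g)=1$. Hence two isomorphic simple connections are related by exactly one isomorphism that preserves the brackets, and we always use this one.

\begin{lem}\label{red}
Let $M$ be an invariant connection.
\begin{enumerate}
\item If $G_1$ is a simple adjoint quotient of $\Gal(M)$, the simple connection attached to the representation $\Lie G_1$ is invariant under a power of $\sigma$.
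\item If $\Gal(M)$ is solvable, $M$ has a complete flag stable under $\nabla$ and a power of $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The functor $\sigma^*$ is an autoequivalence of the tensor category generated by $M$. It induces an automorphism of $\Gal(M)$, defined up to inner automorphisms, which permutes the finitely many simple adjoint quotients.

(2) There is a subconnection $N$ of rank one. The isomorphism classes of such subconnections are finite in number and are permuted by $\sigma^*$, so a power of $\sigma$ fixes the class of $N$. This power acts on the finite-dimensional complex vector space $\Hom(N,M)$. An eigenvector gives a stable line, and we conclude by induction on the rank.
\end{proof}

A \emph{translation factor} is the algebraic closure of a field $\C(y)$, where $y$ is a $K$-point of a commutative algebraic group $J$ and $\sigma^j(y)=y+a$ for some $j\geq1$ and $a\in J(\C)$. Let $J_a$ be the Zariski closure of $\Z a$. The image of $y$ in $J/J_a$ is fixed by $\sigma^j$, so it is constant. Thus the locus of $y$ lies in a coset of $J_a$, and it is also stable under $J_a$. We may therefore assume that $J=J_a$ is connected and that $y$ is its generic point. Taking products, we see that any two translation factors lie in a third. So there is a largest one, which is stable under $\sigma$. \emph{We denote it by $T$.}

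\begin{lem}\label{trans}
A closed form $\eta\in\Omega^1_K$ that is fixed by a power of $\sigma$ lies in $K\otimes_T\Omega^1_T$.
\end{lem}

\begin{proof}
Let $U$ be an affine model on which $\eta$ is regular. Take the semiabelian Albanese variety of $U$, and pull back to it the universal vector extension of its abelian quotient. The Albanese map lifts to the resulting group because $U$ is affine, and the invariant forms of this group represent all of $H^1(U,\C)$. Adding a factor $\mathbb G_a$ to account for an exact form, we obtain a commutative group $J$, a point $y\in J(K)$ and an invariant form $\omega$ with $\eta=y^*\omega$. Passing to a quotient, we may assume that $\omega$ vanishes on no nontrivial connected algebraic subgroup of $J$.

If $\sigma^j(\eta)=\eta$, then $z=\sigma^j(y)-y$ satisfies $z^*\omega=0$. Hence $\omega$ vanishes on the connected subgroup generated by the differences of points of the locus of $z$. This subgroup is trivial, so $z$ is constant and $y\in J(T)$.
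\end{proof}

\begin{lem}\label{transsolv}
An invariant connection over $T$ has solvable Galois group.
\end{lem}

\begin{proof}
By Lemma~\ref{red} it suffices to rule out an invariant simple connection $M$ over $T$. Write $T=\overline{\C(J)}$, where $\sigma$ acts on $\C(J)$ as the translation $t_a$ and $\Z a$ is dense in $J$. The stabilizer in $\Gal(T/\C(J))$ of the isomorphism class of $M$ is open and normalized by $\sigma$. Its fixed field $T'$ is therefore finite over $\C(J)$ and satisfies $\sigma(T')=T'$. By the uniqueness of isomorphisms, $M$ and the isomorphism $\sigma^*M\simeq M$ descend to $T'$. The branch divisor of $T'$ in $J$ is stable under $t_a$, so it is empty. Thus $T'$ is the function field of a connected group isogenous to $J$, on which $\sigma$ again acts as a translation with dense orbits. We may then assume $T'=\C(J)$.

Let $m,q_1,q_2:J\times J\to J$ be the addition and the projections. Direct images preserve holonomicity, holonomic modules are generically connections, and direct images satisfy base change \cite[3.2.3, 3.1.6, 1.7.3]{HTT}. Apply this to $q_2$ and $\mathcal Hom(q_1^*M,m^*M)$. We obtain a connection $W$ on a dense open subset of $J$ whose fiber at $b$ is $\Hom(M,t_b^*M)$, together with a horizontal evaluation map $q_1^*M\otimes q_2^*W\to m^*M$. This open set meets $\Z a$, so $W$ has rank one and the evaluation map is an isomorphism. Restricting to $\{x\}\times J$ for general $x$, we find that $t_x^*M$ is a direct sum of copies of $W$. This contradicts the irreducibility of $M$.
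\end{proof}

Given a connection $M$, we may choose a model $U$ on which it is defined and a dominant morphism $U\to X$, with connected general fiber, to a model $X$ of $T$. If $T=\C$, then $X$ is a point.

\begin{prop}\label{relreg}
An invariant connection is regular singular on the generic fiber of $U\to X$.
\end{prop}

\begin{proof}
Suppose not. By \cite[Thm.~11.9]{Katz}, after changing the model and the basis of $M$, we are in the following situation. There is a divisorial valuation of $\C(U)$ that is trivial on $\C(X)$. There are \'etale coordinates $x_1,\dots,x_n$ on $U$ such that $x_1$ is a uniformizer, and $x_2,\dots,x_n$ are units with algebraically independent residues that include a transcendence basis of $T$. Finally, $\nabla(x_1\partial_1)$ has matrix $x_1^{-\nu}N$, where $\nu\geq1$ and $N$ is integral and not nilpotent modulo $x_1$.

We may assume that $U$ is affine and that $M$ is free on $U$, of rank $r$. Choose a smooth compactification of $U$, a correspondence $p_1,p_2$ representing $\sigma$, and an isomorphism $p_1^*M\simeq p_2^*M$. Spread all these data over a finitely generated ring $R\subset\C$. Let $s$ be a closed point of $\operatorname{Spec}R$, of residue characteristic $p$. The $p$-curvatures $\psi_i=\nabla(\partial_i)^p$ of the reduction $M_s$ are commuting horizontal endomorphisms. The coefficients of $\det(t-\sum u_i\psi_i)$ are therefore killed by every $\partial_i$, and so they are $p$-th powers. Take their $p$-th roots and put $u_i=dx_i$. We get a polynomial
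\[
Q_s=\prod_{j=1}^r(t-\eta_{j,s})\in\Sym(\Omega^1_{U_s})[t],\qquad \eta_{j,s}=\sum_i\mu_{ij}^{1/p}\,dx_i,
\]
where the $(\mu_{ij})_i$ are the joint eigenvalues of the $\psi_i$. For $p>r$ the forms $\eta_{j,s}$ are defined over the separable closure of the function field of $U_s$. For all $s$ in a dense open set we have the following.
\begin{enumerate}
\item $p_1^*Q_s=p_2^*Q_s$. Indeed, the $p$-curvature is $p$-linear in the derivation and commutes with \'etale pullback.
\item The coefficients of $Q_s$ have poles of bounded order on the boundary. Indeed, the entries of $\psi_i$ have poles of order $O(p)$.
\item The forms $\eta_{j,s}$ are closed. The union of their graphs is the $p$-support of $M_s$, and Bitoun's theorem \cite[Thm.~2.2.1]{Bit} states that the $p$-supports of a holonomic module are Lagrangian for $s$ in a dense open set.
\item Some $\eta_{j,s}(\partial_1)$ is nonzero. Indeed, $x_1^p\psi_1=\nabla(x_1\partial_1)^p-\nabla(x_1\partial_1)$ has leading term $x_1^{-p\nu}N^p$, so it is not nilpotent.
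\end{enumerate}

Choose an ultrafilter on the closed points of $\operatorname{Spec}R$ that contains all dense open sets. The ultraproduct of the algebraic closures of the residue fields is algebraically closed, has the cardinality of the continuum, and contains $R$. We identify it with $\C$ over $R$. Then $K$ embeds, compatibly with the $\partial_i$, in the ultraproduct of the separable closures of the function fields of the $U_s$. By (2), the $Q_s$ define a polynomial $Q\in\Sym(\Omega^1_U)[t]$. By (3), $Q$ is a product of factors $t-\eta_j$ with $\eta_j\in\Omega^1_K$ closed. By (1), $\sigma(Q)=Q$, so $\sigma$ permutes the $\eta_j$. Since $\partial_1$ kills $T$, Lemma~\ref{trans} gives $\eta_j(\partial_1)=0$ for all $j$. This contradicts (4).
\end{proof}

\begin{prop}\label{reg}
An invariant simple connection $M$ is regular singular. For a suitable model $U$, its monodromy group on a general fiber $U_b$ of $U\to X$ is Zariski-dense in $G=\Gal(M)$.
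\end{prop}

\begin{proof}
Let $M'$ be the regular singular connection on $U$ with the same local system as $M$. It is invariant. Let $b\in X(\C)$ be generic over a countable field of definition of all the data. The restrictions of $M$ and $M'$ to $U_b$ arise from those to the generic fiber by an extension of constants. By Proposition~\ref{relreg} both are regular singular, so they are isomorphic.

Let $W$ be the finite-dimensional $T$-space of $K$-linear maps $M'\to M$ that are horizontal for $\Der(K/T)$. Horizontal sections commute with extension of constants, so $W$ contains an isomorphism. Moreover, $W$ is an invariant connection over $T$, and $M$ is a quotient of $M'\otimes_TW$. Thus $G$ is a quotient of a subgroup of $\Gal(M')\times\Gal(W)$. The kernel of the projection of this subgroup to $\Gal(M')$ is normal, and it is solvable by Lemma~\ref{transsolv}. So it has trivial image in $G$. Hence $M$ lies in the tensor category generated by $M'$, and is regular singular.

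Replacing $U$ by a finite cover, we may now assume that the monodromy group $\Gamma$ is Zariski-dense in $G$. We may also assume that $U\to X$ is a topological fibration with connected fibers. The monodromy group of $U_b$ is then normal in $\Gamma$, so it is either Zariski-dense or trivial. In the latter case the vectors of $M$ killed by $\Der(K/T)$ would form an invariant simple connection over $T$, contrary to Lemma~\ref{transsolv}.
\end{proof}

\section{Simple connections}\label{s3}

Let $\G$ be a $\Q$-simple adjoint group such that the symmetric space $\D$ of $\G(\R)^+$ is a Hermitian symmetric domain of positive dimension. Let $\Gamma_0$ be a torsion-free arithmetic subgroup of $\G(\Q)^+=\G(\Q)\cap\G(\R)^+$. We call the quasi-projective variety $S=\Gamma_0\backslash\D$ a \emph{Shimura variety}; no congruence condition is imposed on $\Gamma_0$. For $g\in\G(\Q)^+$, the \emph{Hecke correspondence} $S_g\subset S\times S$ is the image of $\D$ under $h\mapsto(h,gh)$.

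\begin{defn}
A \emph{Hecke factor} of $(K,\sigma)$ is a generic point $y\in S(K)$ of a Shimura variety such that $(y,\sigma^j(y))$ lies on a Hecke correspondence for some $j\geq1$. A simple factor of $\Lie\G_\C$ is a representation of $\Gamma_0$, and so defines a regular singular connection on $S$. Its pullback by $y$ is called an \emph{automorphic connection}.
\end{defn}

An automorphic connection is simple, by the Borel density theorem. It is invariant under $\sigma^j$, the isomorphism being induced by $g$. We will prove that there are no other invariant simple connections. We need three known results, in which $U$ is any smooth quasi-projective variety.

\medskip
\noindent\textbf{(A)} (\cite{BDDM,DM}; see also \cite[Thm.~H]{CDY} and its proof.) Let $G$ be a simple group over a $p$-adic field $\mathbb K$, and let $\rho:\pi_1(U)\to G(\mathbb K)$ be Zariski-dense and unbounded. There is an equivariant pluriharmonic map, of logarithmic energy growth, to the Bruhat--Tits building. The $(1,0)$-parts of the differentials of the roots along this map are closed algebraic $1$-forms, and they are the zeros of a monic polynomial $Q_\rho\in\Sym(\Omega^1_U)[t]$. This polynomial depends only on $\rho$ up to automorphisms of $G$, and it commutes with pullback by dominant morphisms. If the forms vanish on a general fiber of a fibration of $U$, then $\rho$ is bounded on the fundamental group of that fiber.

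\medskip
\noindent\textbf{(B)} (\cite[Thm.~1.4, Ch.~10]{Mo06}, \cite[Part~5]{Mo07}, \cite[\S4]{Sim}; see also \cite{DY}.) A semisimple local system $\V$ on $U$ has an essentially unique tame, purely imaginary harmonic metric. Multiplying the Higgs field by a real number $t>0$ defines a tensor autoequivalence $\V\mapsto\V_t$ of the category of semisimple local systems, which commutes with pullback. If $\V$ is irreducible and $\V_t\simeq\V_{t'}$ for some $t\neq t'$, then $\V$ underlies a polarized complex variation of Hodge structure. This variation is unique up to a shift of the grading \cite[1.13]{De87}.

\medskip
\noindent\textbf{(C)} (\cite[\S9]{Gri}, \cite[Thm.~1.1]{BBT}.) Let $\Phi:\tilde U\to\D$ be the period map of a polarized integral variation of Hodge structure with neat monodromy group $\Gamma$. The closure $\Sigma$ of its image is an irreducible analytic subset of $\D$, whose dimension is the rank of $\Phi$, and $\Gamma\backslash\Sigma$ has finite volume. If $\dim\Sigma>0$, there is a nonconstant $\Gamma$-invariant meromorphic function $\tilde f$ on $\Sigma$ such that $\tilde f\circ\Phi\in\C(U)$.

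\medskip
For the rest of this section, $M$ is an invariant simple connection with solution space $\g$ and Galois group $G$. By Proposition~\ref{reg}, it is determined by its local system $\V$ on a model $U$, and we may assume that the monodromy $\rho:\pi_1(U)\to G$ has Zariski-dense image $\Gamma$. For $j\geq1$, choose a correspondence $p_1,p_2:Z_j\to U$ representing $\sigma^j$ on which $p_1^*\V\simeq p_2^*\V$. After a choice of base points and paths, this isomorphism gives an element $g_j\in\Aut(\g)$ such that
\begin{equation}\label{comm}
\rho\circ p_{2*}=g_j(\rho\circ p_{1*})g_j^{-1}.
\end{equation}
The images of $\rho\circ p_{1*}$ and $\rho\circ p_{2*}$ have finite index in $\Gamma$.

\begin{lem}\label{integral}
The eigenvalues of the elements of $\Gamma$ are algebraic integers.
\end{lem}

\begin{proof}
The statement does not depend on the model, so we take $U\to X$ as in Proposition~\ref{reg}. Suppose that some eigenvalue is not an algebraic integer. Take a finitely generated field that contains it and over which $\g$, $\Gamma$ and $g_1$ are defined. Embed this field in a $p$-adic field so that the eigenvalue has absolute value greater than $1$. Then $\rho$ is unbounded.

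By \eqref{comm} and (A) we have $p_1^*Q_\rho=p_2^*Q_\rho$, so $\sigma$ permutes the zeros of $Q_\rho$. By Lemma~\ref{trans} these forms vanish on a general fiber $U_b$. Hence the monodromy group $\Gamma_b$ of $U_b$ is bounded. Being Zariski-dense, $\Gamma_b$ spans $\End(\g)$, so it generates an order in this algebra. The group $\Gamma$ normalizes this order and consists of matrices of determinant $1$. It is therefore bounded, a contradiction.
\end{proof}

\begin{prop}\label{vhs}
There are a totally real number field $k$ and a $k$-form $\g_k$ of $\g$, stable under $\Gamma$ and all the $g_j$, with the following properties.
\begin{enumerate}
\item The group $\Gamma$ preserves a lattice in $\g_k$. It is Zariski-dense in the adjoint $\Q$-group $\G$ whose Lie algebra is $\g_k$, viewed over $\Q$.
\item The corresponding rational local system underlies a unique polarizable variation of Hodge structure of weight $0$ for which the bracket is a morphism.
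\end{enumerate}
\end{prop}

\begin{proof}
The construction of $\g_k$ follows Vinberg \cite{Vin}. Let $k$ be generated by the traces of the elements of $\Gamma$. It is a number field, by Lemma~\ref{integral} and the finite generation of $\Gamma$. As $\Gamma$ spans $\End(\g)$ and the trace form is nondegenerate, $k[\Gamma]$ is a $k$-form of $\End(\g)$ and $\mathcal O_k[\Gamma]$ is an order in it. The Zariski closure $G$ of $\Gamma$ is defined over $k$ for this structure. Hence $\g_k=\ad(\g)\cap k[\Gamma]$ is a $k$-form of $\g$ that contains a $\Gamma$-stable lattice. Every subgroup of finite index in $\Gamma$ spans $k[\Gamma]$ over $k$. By \eqref{comm}, the $g_j$ therefore normalize $k[\Gamma]$ and preserve $\g_k$.

For $\tau:k\to\C$, let $\V^\tau$ be the local system given by $\g_k\otimes_\tau\C$. The $\V^\tau$ have distinct characters, so Goursat's lemma shows that $\Gamma$ is Zariski-dense in $\G_\C$. This proves (1).

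Each $\V^\tau$ is again the local system of an invariant simple connection. By (B), so is $\V^\tau_t$ for every $t>0$. By Lemma~\ref{integral}, all these local systems have algebraic characters. Since $\pi_1(U)$ is finitely generated, they fall into countably many isomorphism classes. Thus $\V_t^\tau\simeq\V_{t'}^\tau$ for some $t\neq t'$, and $\V^\tau$ underlies a polarized complex variation of Hodge structure.

The polarization and the Killing form $\kappa$ give $\overline{\V^\tau}\simeq(\V^\tau)^*\simeq\V^\tau$. Hence $\tau(k)\subset\R$. The bracket spans the space of horizontal maps $\Lambda^2\V^\tau\to\V^\tau$, so it is homogeneous, by the theorem of the fixed part. Exactly one shift of the grading gives it degree $0$. By uniqueness, complex conjugation exchanges the degrees $p$ and $-p$ of this normalized grading. We thus have a real variation of weight $0$, which by Schur's lemma is polarized by $\kappa$ or $-\kappa$. Choose $\alpha\in k$ having the required sign at every $\tau$. Then $\operatorname{Tr}_{k/\Q}(\alpha\kappa)$ polarizes the direct sum of the $\V^\tau$. This proves (2).
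\end{proof}

The main result of this section is the following classification.

\begin{thm}\label{simple}
Every invariant simple connection over $K$ is automorphic for some Hecke factor of $(K,\sigma)$.
\end{thm}

\begin{proof}
Passing to a finite cover of $U$, we may assume that $\Gamma$ lies in a neat arithmetic subgroup $\Gamma_0\subset\G(\Q)^+$. The Hodge decomposition at a point of $\tilde U$ is a grading of the Lie algebra, so it is given by a homomorphism from the circle to $\G(\R)^+$. These homomorphisms lie in one conjugacy class $\D=\prod_\tau\D^\tau$, which has compact isotropy groups. Let $\Phi:\tilde U\to\D$ be the period map, and let $\Sigma$ be as in (C). By the uniqueness in Proposition~\ref{vhs}(2), the isomorphism $p_1^*\V\simeq p_2^*\V$ on $Z_j$ preserves Hodge structures. So for suitable lifts to the universal covers,
\begin{equation}\label{period}
\Phi\circ\tilde p_2=g_j\circ\Phi\circ\tilde p_1 .
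\end{equation}
Since $\Sigma$ is irreducible, it follows that $g_j\Sigma=\Sigma$.

Write $\g^\tau=\g_k\otimes_\tau\R$. If $\g^\tau$ is compact, all the degrees in $\V^\tau$ have the same parity. The Hodge filtration is then horizontal, by Griffiths transversality. It is therefore trivial, and $\D^\tau$ is a point. Let $I$ be the set of the remaining $\tau$. It is nonempty, because $\Gamma$ is infinite and discrete. For $\tau\in I$ the space $\D^\tau$ has infinite volume. Also $\dim\Sigma>0$, since $\Gamma$ fixes no point of $\D$.

Let $\Delta\subset\prod_{\tau\in I}\Aut(\g^\tau)$ be the closed subgroup that preserves $\Sigma$. It contains the images of $\Gamma$ and of the $g_j$. Its Lie algebra is normalized by the Zariski-dense group $\Gamma$, so it equals $\bigoplus_{\tau\in I_1}\g^\tau$ for some $I_1\subset I$. Put $I_2=I\setminus I_1$ and $\D_1=\prod_{\tau\in I_1}\D^\tau$. Then $\Sigma=\D_1\times\Sigma_2$, and the projection of $\Delta$ to the factors indexed by $I_2$ is discrete.

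We claim that $I_2$ is empty. Suppose not. The group $\Gamma\subset\G(\Q)$ injects into each factor and is torsion-free. So it acts freely and properly discontinuously on $\Sigma_2$, and
\[
\vol(\Gamma\backslash\Sigma)=\vol(\D_1)\vol(\Gamma\backslash\Sigma_2).
\]
The left side is finite, so $I_1$ is empty. Thus $\Delta$ is discrete and acts properly on $\Sigma$ by isometries. The finiteness of the volume now gives $[\Delta:\Gamma]<\infty$.

Take $f=\tilde f\circ\Phi\in\C(U)$ as in (C). By \eqref{period}, the minimal polynomial of $\sigma^j(f)$ over $\C(U)$ annihilates $\tilde f\circ g_j\circ\Phi$. This function depends only on the coset $\Gamma g_j$, so only finitely many minimal polynomials occur. Hence the nonconstant element $f$ has a finite orbit under $\sigma$. This contradiction proves the claim.

Thus $\Sigma=\D$. As $\Phi$ is horizontal, only the degrees $-1,0,1$ occur, and $\D$ is a Hermitian symmetric domain. By Borel's theorem \cite{Bor}, the dominant holomorphic map $U\to S=\Gamma_0\backslash\D$ is algebraic. It defines a generic point $y\in S(K)$. By \eqref{period}, $(y,\sigma(y))$ lies on the correspondence given by the automorphism $g_1$ of $\G$. Hence $(y,\sigma^j(y))$ lies on the correspondence given by an element of $(\Gamma_0g_1)^j\Gamma_0$. This element is in $\G(\Q)^+$ when $j$ is divisible by the number of components of $\Aut(\Lie\G_\R)$. So $y$ is a Hecke factor. By construction, $\V$ is the pullback of the local system on $S$ attached to a simple factor of $\Lie\G_\C$.
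\end{proof}

\section{Integrable systems}\label{s4}

We say that $\sigma$ \emph{comes from a rational map} if $\sigma(\C(U))\subset\C(U)$ for some model $U$.

\begin{lem}\label{nohecke}
If $\sigma$ comes from a rational map, then $(K,\sigma)$ has no Hecke factor.
\end{lem}

\begin{proof}
Put $K_0=\C(U)$, and suppose that $y\in S(K)$ is a Hecke factor. Replacing $\sigma$ by a power, we may assume that every $(y,\sigma^j(y))$ is the generic point of a Hecke correspondence. Since $\sigma^j(K_0)\subset K_0$, the degree of $\sigma^j(y)$ over $K_0$ is at most that of $y$. The algebraic closure of $\C(y)$ in $K_0(y)$ is finite over $\C(y)$. It follows that the degree of $\sigma^j(y)$ over $\C(y)$ is bounded as well.

There are only finitely many Hecke correspondences of bounded degree. Indeed, the degree of $S_g$ is the index of $\Gamma_0\cap g^{-1}\Gamma_0g$ in $\Gamma_0$, and $g$ conjugates this subgroup onto another of the same index. The group $\Gamma_0$ has finitely many subgroups of bounded index, and each has finite index in its normalizer. So $y$ has a finite orbit under $\sigma$, which is impossible.
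\end{proof}

\begin{thm}\label{main}
\leavevmode
\begin{enumerate}
\item Let \eqref{sys} be integrable, with connection $M$. For every simple adjoint quotient $G_1$ of $\Gal(M)$, the connection attached to $\Lie G_1$ is automorphic for some Hecke factor. In particular, $G_1$ is not of type $G_2$, $F_4$ or $E_8$.
\item The pair $(K,\sigma)$ has no Hecke factor if and only if every connection invariant under a power of $\sigma$ has solvable Galois group.
\item If $(K,\sigma)$ has no Hecke factor, for instance if $\sigma$ comes from a rational map, then the $\sigma$-Galois group of every integrable or projectively integrable system has solvable identity component.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Combine Lemma~\ref{red}(1) and Theorem~\ref{simple}. The three types listed have no Hermitian real form.

(2) One implication follows from (1). The automorphic connections give the other.

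(3) In the integrable case, Lemma~\ref{red}(2) makes the system for a power of $\sigma$ triangular. If \eqref{sys} is projectively integrable with group $H$, then the system with matrix $A\otimes{}^tA^{-1}$ is integrable. Its group is the quotient of $H$ by the scalar matrices in $H$, so $H^0$ is solvable. The assertion about rational maps is Lemma~\ref{nohecke}.
\end{proof}

We next determine when a solvable invariant connection can be nontrivial. An \emph{eigenform} is a nonzero closed form $\eta\in\Omega^1_K$ such that $\sigma^j(\eta)=\lambda\eta$ for some $j\geq1$ and $\lambda\in\C^\times$.

Let $H^1(K)$ be the space of closed forms modulo exact forms. It is the direct limit of the spaces $H^1(U,\C)$ over all models, so it has a rational structure preserved by $\sigma$. By \cite[\S3.2]{De71} there is a $\sigma$-stable decomposition
\begin{equation}\label{hodge}
H^1(K)=\Lambda\oplus\overline{\Lambda_0},
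\end{equation}
where $\Lambda$ is the space of logarithmic forms and $\Lambda_0$ the space of forms of the first kind. Hence every eigenvector of a power of $\sigma$ in $H^1(K)$ gives an eigenform, with the same or the conjugate eigenvalue.

\begin{lem}\label{solv}
Let $M$ be an invariant connection with solvable Galois group. If no nonzero closed form is fixed by a power of $\sigma$, then $\Gal(M)$ is unipotent. If there is no eigenform, then $\Gal(M)$ is trivial.
\end{lem}

\begin{proof}
For the first assertion we may assume, by Lemma~\ref{red}(2), that $M$ is given by $dy=\eta y$ with $\sigma(\eta)-\eta=du/u$. Write $\eta=\eta_1+\eta_2$, where $\eta_2\in\Lambda$ and the class of $\eta_1$ lies in $\overline{\Lambda_0}$. Then $\sigma(\eta_1)-\eta_1$ is logarithmic and has its class in $\overline{\Lambda_0}$, so it vanishes. Hence $\eta_1=0$.

Apply to the periods of $\eta$ any $\Q$-linear map $\C\to\Q$ that kills $2\pi i$. The result is a class fixed by $\sigma$, so it is zero. Thus $\eta$ is logarithmic with periods in $2\pi i\Q$, and $\exp\int\eta$ is algebraic. This proves the first assertion.

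If $\Gal(M)$ is unipotent and nontrivial, then $\Hom(\Gal(M),\mathbb G_a)$ is a nonzero, finite-dimensional, $\sigma$-stable subspace of $H^1(K)$. It contains an eigenvector, so there is an eigenform.
\end{proof}

\subsection{Example}
We show that the hypothesis in Theorem~\ref{main}(3) cannot be omitted. Let $\G=\mathrm{PGSp}_{2m}$, let $\D$ be the Siegel upper half space, and let $\Gamma_0$ be a neat principal congruence subgroup. Let $F_0$ be the field of meromorphic functions on $\D$ that are invariant under the translations in $\Gamma_0$, and put $\sigma(f)(\tau)=f(2\tau)$. A function fixed by $\sigma$ is invariant under a dense group of real translations, so it is constant. Extend $\sigma$ to $\overline{F_0}$ and let $K=\overline{\C(S)}$. Then $\sigma(K)=K$ and $K^\sigma=\C$, and the tautological point of $S(K)$ is a Hecke factor.

Consider the integrable system given by the automorphic connection $M$. Suppose that its $\sigma$-Galois group has solvable identity component. Then a power of $\sigma$ preserves a complete flag in $M$. Let $\mathcal B$ be the variety of complete flags in $\Lie\G_\C$. The flag defines an algebraic multisection of $\Gamma_0\backslash(\D\times\mathcal B)\to S$. Let $\Sigma$ be an irreducible component of its preimage in $\D\times\mathcal B$.

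The stabilizer of $\Sigma$ in $\G(\R)^+$ contains a subgroup of finite index in $\Gamma_0$. It also meets the infinitely many double cosets that correspond to the powers of $\sigma$ preserving the flag. So it is not discrete. Its Lie algebra is an ideal, so it is all of $\G(\R)^+$. It follows that $\Sigma\to\D$ has finite fibers, and that the connected isotropy group $\mathrm U(m)/\{\pm1\}$ of a point of $\D$ fixes a complete flag. This is impossible for $m\geq2$.

\section{Hypertranscendence}\label{s5}

Fix a transcendence basis $x_1,\dots,x_n$ of $K$. A \emph{$\sigma d$-field} is a field $F\supset K$, with an endomorphism extending $\sigma$ and commuting derivations extending the $\partial_i$, such that the map $d:f\mapsto\sum\partial_i(f)\,dx_i$ commutes with $\sigma$. An element $f\in F$ is \emph{differentially algebraic} if $f$ and all its partial derivatives generate a field of finite transcendence degree over $K$. Otherwise it is \emph{hypertranscendental}.

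Let $f$ be a differentially algebraic entry of a solution of \eqref{sys} in $F^r$. The span $V_0$ of the $\sigma^j(f)$ over $K$ is finite-dimensional and consists of differentially algebraic elements. By the chain rule, the span $V_j$ of the derivatives of order at most $j$ of elements of $V_0$ is stable under $\sigma$. For large $j$, the field $K(V_{j+1})$ is algebraic over $K(V_j)$, and hence stable under the $\partial_i$. We put $V=V_{j+1}$ and $L=K(V)$.

A basis $v$ of $V$, written as a column, satisfies a system $\sigma(v)=A'v$. Replacing $\sigma$ by a power, we may assume that this system has a Picard--Vessiot field $E=K(\mathcal Y)$ with connected group $H$. For $\zeta\in\h=\Lie H$, let $\partial_\zeta$ be the $K$-derivation of $E$ with $\partial_\zeta(\mathcal Y)=\mathcal Y\zeta$. These derivations commute with $\sigma$ and span $\Der(E/K)$.

The next proposition attaches an invariant connection to $f$. It is a variant of Lie's theorem on superposition rules, and takes the place of the classification of differential algebraic groups used in \cite{AS,ADH}.

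\begin{prop}\label{lie}
There are a finite-dimensional complex Lie algebra $\fl\supset\h$, a $\sigma$-fixed form $\omega\in\Omega^1_E\otimes\fl$, and a $K$-subspace $M\subset\Der(L/K)$ of dimension $\dim\fl$, with the following properties.
\begin{enumerate}
\item The components of $\omega$ are linearly independent over $E$. Moreover $d\omega+\frac12[\omega,\omega]=0$, and $\omega(\partial_\zeta)=\zeta$ for $\zeta\in\h$.
\item The operators $[\partial_i,\,\cdot\,]$ make $M$ an invariant connection. If $\Gal(M)$ is solvable, so is $\fl$.
\item If $\fl=\h$, then $V$ is stable under the $\partial_i$.
\item If $L^\sigma=\C$, then $\trdeg(L/K)\leq\dim\h$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal E$ be the fraction field of the domain $L\otimes_KE$. The vector $c=\mathcal Y^{-1}v$ is fixed by $\sigma$. Put $C=\C(c)$. Since $E^\sigma=\C$, the usual argument with a shortest relation shows that $C$ and $E$ are linearly disjoint over $\C$, and that $C\otimes_\C E$ has no nonzero proper $\sigma$-stable ideal. The fraction field of this ring is $\mathcal E$. The same argument shows that forms in $(\Omega^1_E)^\sigma$ that are linearly independent over $\C$ remain so over $E$.

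The derivations of $L$ and of $E$ combine to give a flat derivation $D:\mathcal E\to\mathcal E\otimes_E\Omega^1_E$, which commutes with $\sigma$ and $H$. If $u\in C$, then $Du$ is fixed by $\sigma$. Its ideal of denominators in $C\otimes E$ is $\sigma$-stable, so $Du\in C\otimes_\C(\Omega^1_E)^\sigma$. We can therefore write
\[
D|_C=\sum_i\xi_i\otimes\omega_i=:\omega,
\]
with linearly independent $\xi_i\in\Der(C/\C)$ and linearly independent $\omega_i\in(\Omega^1_E)^\sigma$. Let $\fl$ be the complex span of the $\xi_i$.

(1) For $\partial\in\Der(E/\C)$ we have $D_\partial=\partial+\omega(\partial)$ on $C\otimes E$. Flatness gives
\[
d\omega(\partial,\partial')+[\omega(\partial),\omega(\partial')]=0.
\]
Choosing $\partial,\partial'$ from a family dual to the $\omega_i$, we find that $[\xi_i,\xi_j]$ lies in $(E\otimes\fl)\cap\Der(C/\C)=\fl$. So $\fl$ is a Lie algebra. The constants $\omega_i(\partial_\zeta)$ show that $\omega(\partial_\zeta)\in\fl$, and this derivation is the action $c\mapsto-\zeta c$ of $\zeta$ on $C$. The action is faithful, because the entries of $c$ are linearly independent over $\C$. This embeds $\h$ in $\fl$.

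(2) The group $H$ acts algebraically on $\fl$. Put $M=(E\otimes\fl)^H$, viewed inside $\Der(\mathcal E/E)$. The elements of $M$ preserve $L=\mathcal E^H$. Since $E$ is the function field of a trivial $H$-torsor over $K$, we have $E\otimes_KM=E\otimes\fl$. The operators $[D_\partial,\,\cdot\,]=\partial+\ad\omega(\partial)$ preserve $E\otimes\fl$. If $\partial$ extends $\partial_i$, then $D_\partial$ restricts to $\partial_i$ on $L$, so $[\partial_i,M]\subset M$. Conjugation by $\sigma$ preserves $M$, and makes it an invariant connection.

Suppose that $\Gal(M)$ is solvable. Lemma~\ref{red}(2) gives a complete flag in $E\otimes\fl$ that is stable under a power of $\sigma$ and under all the operators $\partial+\ad\omega(\partial)$. The first property shows that the flag comes from a flag in $\fl$. The second shows that the latter is preserved by every $\ad\xi_i$. Hence $\fl$ is solvable.

(3) If $\fl=\h$, the $\xi_i$ act linearly on $c$. Differentiating $v=\mathcal Yc$, we find that the entries of $\partial_i(v)$ lie in $EV\cap L=V$.

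(4) We have $C^H\subset L^\sigma=\C$. By Rosenlicht's theorem, $H$ has a dense orbit on the locus of $c$. This locus has dimension $\trdeg(\mathcal E/E)=\trdeg(L/K)$.
\end{proof}

\begin{thm}\label{factor}
Suppose that $(K,\sigma)$ has no Hecke factor. Then every differentially algebraic entry of a solution of \eqref{sys} is annihilated by a product $(\sigma^j-a_1)\cdots(\sigma^j-a_m)$ with $j\geq1$ and $a_i\in K$. In particular, if $r\geq2$ and the identity component of the $\sigma$-Galois group of \eqref{sys} acts irreducibly, every nonzero entry of a solution is hypertranscendental.
\end{thm}

\begin{proof}
By Theorem~\ref{main} and Proposition~\ref{lie}, $\fl$ is solvable. Hence so is $H$, and $V$ has a complete flag stable under a power of $\sigma$. This gives the factorization. Under the hypothesis of the second assertion, the entries of a nonzero solution span a module of dimension $r$ that is irreducible for every power of $\sigma$. It coincides with $V_0$, and so cannot lie in a module with a complete flag.
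\end{proof}

\begin{thm}\label{dich}
The following conditions are equivalent.
\begin{enumerate}
\item The pair $(K,\sigma)$ has no Hecke factor and no eigenform.
\item Every connection invariant under a power of $\sigma$ is trivial.
\item For every power $\sigma'$ of $\sigma$ and every $\sigma'd$-field $F$ in which $\ker d=\C$, each entry of a solution in $F$ of a linear $\sigma'$-difference system over $K$ either lies in $K$ or is hypertranscendental.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem~\ref{main} and Lemma~\ref{solv} show that (1) implies (2). Conversely, a Hecke factor gives a nontrivial invariant connection. So does an eigenform $\eta$ that is not exact, through the equation $dy=\eta$. Suppose that $\eta=dh$ is an eigenform, so that $\sigma^j(h)=\lambda h+\mu$. If $\lambda\neq1$, we may assume $\mu=0$, and then $dh/h$ is an eigenform that is not exact. If $\lambda=1$, the connection $dy=y\,dh$ is invariant and nontrivial. Thus (2) implies (1).

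Suppose that $M$ is a nontrivial connection invariant under $\sigma'$. By the uniqueness of Picard--Vessiot extensions, $\sigma'$ extends to the Picard--Vessiot field of $M$ and commutes with $d$. It preserves the finite-dimensional $K$-space spanned by the entries of a fundamental matrix. These entries are differentially algebraic and do not all lie in $K$. Thus (3) implies (2).

Finally, assume (1) and (2). Let $f$ be a differentially algebraic entry of a solution, and apply Proposition~\ref{lie}. The algebra $\fl$ is solvable. If $\fl=\h$, then $V$ is an invariant connection. It is trivial, so it is spanned by elements of $\ker d$, and $f\in K$.

We show that $\fl\neq\h$ is impossible. By Lie's theorem, a maximal proper subalgebra $\mathfrak m\supset\h$ has codimension one. The quotient of $\fl$ by the largest ideal in $\mathfrak m$ is then either one-dimensional or the algebra of the affine group of the line. We therefore get constant linear combinations $\omega'\neq0$ and $\omega''$ of the components of $\omega$ such that
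\[
\omega'(\partial_\zeta)=0\quad(\zeta\in\h),\qquad d\omega'=\omega''\wedge\omega',\qquad d\omega''=0.
\]
The Lie derivative of $\omega'$ along $\partial_\zeta$ is $\omega''(\partial_\zeta)\,\omega'$. Hence $\omega'=e\beta$ with $e\in E^\times$ and $\beta\in\Omega^1_K$, and $\partial_\zeta(e)=\omega''(\partial_\zeta)e$. The closed form $\gamma=\omega''-de/e$ kills every $\partial_\zeta$, so it lies in $\Omega^1_K$. We have $d\beta=\gamma\wedge\beta$.

Since $\omega'$ and $\omega''$ are fixed by $\sigma$, the element $a=\sigma(e)/e$ lies in $K$ and satisfies
\[
\sigma(\beta)=a^{-1}\beta,\qquad\sigma(\gamma)=\gamma-da/a.
\]
So $dy=-\gamma y$ is an invariant connection, and by (2) it has a solution $y\in K^\times$. Then $y\beta$ is closed, and $\sigma(y)=\lambda ay$ for a constant $\lambda$. Hence $y\beta$ is an eigenform, contrary to (1).
\end{proof}

If $\sigma$ comes from a rational map, the product of the conjugates of an eigenform over $\C(U)$ is a symmetric differential that an iterate of the map multiplies by a constant. So the conditions of Theorem~\ref{dich} hold whenever no iterate preserves an algebraic web of hypersurfaces.

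We end with Mahler functions of $n$ variables $z=(z_1,\dots,z_n)$. The case $n=1$ is in \cite{ADH}. For series with algebraic coefficients, and for a somewhat larger class of matrices, the alternative ``rational or transcendental'' is in \cite{Bre}.

\begin{cor}\label{mahler}
Let $P$ be a nonsingular $n\times n$ matrix of nonnegative integers with no root of unity as an eigenvalue, and let $\sigma(z_i)=\prod_jz_j^{P_{ij}}$. Let $F_0$ be the fraction field of $\C[[z]]$, and let $A\in\GL_r(\C(z))$. Then every entry $f$ of a solution of \eqref{sys} in $F_0^r$ is rational or hypertranscendental.
\end{cor}

\begin{proof}
Extend $\sigma$ to $F=\overline{F_0}$, and put $K=\overline{\C(z)}$. By \cite[Thm.~3.1]{Nis}, an element $u\in F_0$ with $\sigma^j(u)=\lambda u+\mu$ for some $\lambda,\mu\in\C$ is constant. The same holds for $u\in F$. Indeed, the trace of $u$ is constant, so after a translation we may assume that $\mu=0$; the coefficients of the minimal polynomial are then eigenvectors of $\sigma^j$. It follows that every finite-dimensional complex subspace of $F$ stable under $\sigma^j$ consists of constants.

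The coefficients of an eigenform in the basis $dz_i/z_i$ span such a subspace. So every eigenform is $\sum c_i\,dz_i/z_i$ with $c_i\in\C$. None of these forms is fixed by a power of $\sigma$, and none is of the first kind. By Theorem~\ref{main} and Lemmas~\ref{nohecke} and~\ref{solv}, every invariant connection has unipotent Galois group. By \eqref{hodge}, every eigenvector in $H^1(K)$ is the class of a form $\sum c_i\,dz_i/z_i$.

Suppose that $f$ is differentially algebraic, and let $V$ and $L$ be as above. We claim that extending scalars from $K$ to $L$ does not change the Galois group of an invariant connection. Otherwise the smaller group lies in the kernel of a nontrivial homomorphism to $\mathbb G_a$, and there is $y\in L\setminus K$ with $dy\in\Omega^1_K$. The classes of all such forms $dy$, together with $0$, make up a $\sigma$-stable subspace of $H^1(K)$. By the Kolchin--Ostrowski theorem, its dimension is at most $\trdeg(L/K)$. It therefore contains an eigenvector, and some nonzero form $\sum c_i\,dz_i/z_i$ has a primitive in $F$. Taking a trace gives a primitive in $F_0$. This is impossible, since a derivative has no residue along $z_i=0$. The claim follows.

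The kernel of the natural map $L\otimes_KM\to\Der(L/K)$ is a horizontal subspace. By the claim it comes from a subspace of $M$, so it is zero. Proposition~\ref{lie}(4) now gives
\[
\dim\fl\leq\trdeg(L/K)\leq\dim\h.
\]
Hence $\fl=\h$, and $V$ is an invariant connection. The inclusion $V\subset L$ is a horizontal element of $L\otimes_KV^*$. By the claim it lies in $V^*$, so $V\subset K$. Thus $f$ is algebraic.

Let $K_1$ be the finite extension of $\C(z)$ generated by the $\sigma^j(f)$. Since $A$ is invertible, $\sigma(K_1)$ generates $K_1$ over $\C(z)$. So the corresponding cover of $\mathbb G_m^n$ is isomorphic to its pullback under the \'etale map given by $P$. A reduced equation $q$ of its branch divisor therefore satisfies $\sigma(q)=\lambda z^mq$. Then $\sigma$ permutes the ratios of the terms of $q$. These ratios are therefore constant, and $q$ is a monomial. The cover is thus unramified, and $K_1\subset\C(z_1^{1/N},\dots,z_n^{1/N})$ for some $N$. This last field meets $F_0$ in $\C(z)$, so $f$ is rational.
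\end{proof}

\end{document}
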